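\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
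\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\ba}{\boldsymbol a}
\newcommand{\Gd}{\Gamma^{\rm d}}
\newcommand{\God}{\Gamma^{\rm od}}
\newcommand{\xd}{\xi_{\rm d}}
\newcommand{\xod}{\xi_{\rm od}}
\allowdisplaybreaks

\title{On the bulk spectrum of random graph lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a random $N$-lift of a finite weighted graph which has no leaves and is not a cycle. We prove that, throughout the bulk, the eigenvalue counting function stays within $O(\log N)$ of the prediction of the universal cover. This gives the local law down to the eigenvalue spacing and rigidity with precision $N^{-1}\log N$. Away from finitely many energies, the counting function and the individual eigenvalues have Gaussian fluctuations, with the variance of the GOE or of the GUE according to the symmetry class. The same results hold for uniform random regular graphs of any fixed degree $d\ge3$, where they improve the known factor $N^{o(1)}$ in bulk rigidity to $\log N$. The proof is a discrete characteristic flow which reveals the edges one at a time.
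\end{abstract}

\maketitle

\section{Introduction}

Sparse random graphs are expected to share the spectral statistics of Wigner matrices, although each row of their adjacency matrix has only a bounded number of nonzero entries \cite{JMRR}. The basic quantitative form of this expectation is \emph{eigenvalue rigidity}: each eigenvalue should lie within a few level spacings of a deterministic location. For random regular graphs of fixed degree, the \emph{local law} for the resolvent was proved by Bauerschmidt, Huang and Yau \cite{BHY} for large degrees, and by Huang and Yau \cite{HY} for all $d\ge3$. Huang, McKenzie and Yau then obtained rigidity up to a factor $N^{o(1)}$, as well as edge universality \cite{HMY1,HMY2}. These proofs rest on local resampling and on a precise analysis of the scalar quadratic equation of the regular tree.

The natural generalization of a random regular graph is the \emph{random lift} \cite{AL}. One takes $N$ copies of each vertex of a fixed base graph and replaces each edge by a uniformly random perfect matching. Locally, the lift looks like the universal cover of the base graph. The Green function of this tree solves a system of algebraic equations, which in general has no explicit solution, and its spectrum may have many bands \cite{Ao,ABS}. On the macroscopic scale, random lifts are well understood. Bordenave and Collins \cite{BC} proved Friedman's conjecture \cite{Fr} that the new eigenvalues stay close to the spectrum of the tree; see \cite{CGTV} for another, quantitative, approach. Quantum ergodicity is also known \cite{AS}. The small scales are much less understood. Standard concentration controls the counting function only up to $\sqrt N$, and to our knowledge no local law near the scale of the eigenvalue spacing was available for a general base graph.

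We settle this problem in the bulk of the spectrum. There are two main results. Theorem~\ref{thm:main} shows that the counting function is within $O(\log N)$ of its deterministic approximation, uniformly in the energy. This is the order of the maximal deviation for the GUE and for Wigner matrices \cite{CFLW,BLZ}. Theorem~\ref{thm:clt} identifies the fluctuation at a fixed energy: it is Gaussian with variance $(\beta\pi^2)^{-1}\log N$, exactly as in the theorems of Gustavsson \cite{Gu} and O'Rourke \cite{OR} for the Gaussian ensembles. Both results extend to uniform random regular graphs (Theorem~\ref{thm:reg}) and appear to be new there as well.

Our method comes from the work of Cipolloni, Erd\H os and Henheik \cite{CEH} on the Rosenzweig--Porter model $H_0+\lambda W$. They insert the randomness gradually and move the spectral parameter along a \emph{characteristic flow}, an idea which goes back to Pastur \cite{Pa} and von Soosten and Warzel \cite{SW}. Two points of \cite{CEH} matter for us. First, the deterministic approximation is preserved by the flow, and the Ward identity, weighted by the imaginary part of this approximation, closes the estimates for every $H_0$. No analysis of the shape of the density is needed. Second, their two-resolvent estimates close on averaged quantities alone.

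A lift has no Gaussian component, so we need a different flow. We reveal the edges one at a time, and every half-edge which is not yet matched carries the self-energy of the infinite branch that it would lead to in the universal cover. Each step trades two such self-energies for an actual edge. The deterministic approximation is again preserved, and the weighted Ward identity again shows that averaged errors are not amplified. We never prove an entrywise law. This allows us to \emph{reject} the rare steps in which a short cycle or a resonance would appear, since each rejection costs only $O(1)$ in the counting function. What remains is essentially a martingale whose step has variance of order $1/n$ when $n$ edges of each type are left. Its total variance is $\sum_n1/n\approx\log N$.

Several ingredients have precedents. Attaching trees to a boundary is central in \cite{BHY,HY}. Adding edges one at a time is familiar from the interpolation method for sparse graphs \cite{BGT}. Our factorization of the determinant is a sequential form of the weighted Ihara--Bass formula \cite{An,BC}, and its deterministic factor is the Floquet function of \cite{BBGSS}. A factorization with steps of variance $1/n$ was found for Haar unitary matrices in \cite{BHNY}.

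\subsection*{Notations}
We set $[N]=\{1,\dots,N\}$. The operator norm is $\|\cdot\|$, the Hilbert--Schmidt norm is $\|\cdot\|_{\rm hs}$, and traces are not normalized. For a matrix, $\Im A=(A-A^*)/2\ii$. Constants $c,C>0$, and those implicit in $\lesssim$, $\sim$ and $O(\cdot)$, depend only on the weighted base graph and on the energy interval, unless stated otherwise. We write $O_\P(1)$ for a tight sequence of random variables.

\section{Main results}

Let $\mathsf G$ be a finite connected graph with vertex set $\mathsf V$. Loops and multiple edges are allowed. Every edge $e=\{i,\bar i\}$ has two orientations $i\ne\bar i$. The set of oriented edges is $\mathcal I$, with $m:=|\mathcal I|$, and $i\in\mathcal I$ runs from $i_-$ to $i_+$. We write $i\to j$ if $i_+=j_-$ and $j\ne\bar i$.

\begin{assumption}\label{ass}
Every vertex of $\mathsf G$ has degree at least two, and some vertex has degree at least three. We are given weights $p_i=\overline{p_{\bar i}}\in\C\setminus\{0\}$ for $i\in\mathcal I$, and a potential $q_v\in\R$ for $v\in\mathsf V$.
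\end{assumption}

Under this assumption the relation $\to$ is irreducible \cite{KS}. Let $\pi_i=\pi_{\bar i}^{-1}$ be uniform permutations of $[N]$, independent for different edges. The random lift is the Hermitian matrix on $\C^{\mathsf V\times[N]}$ given by
\begin{equation}
(H\psi)(v,\alpha)=q_v\psi(v,\alpha)+\sum_{i:\,i_-=v}p_i\,\psi(i_+,\pi_i(\alpha)).
\end{equation}
Its eigenvalues are $\lambda_1\le\lambda_2\le\dots$, and $\cN(E):=\#\{k:\lambda_k\le E\}$.

The same weights define an operator $H_{\mathsf T}$ on the universal cover of $\mathsf G$. Let $\mu_v$ be its spectral measure at a vertex above $v$, let $g_v(z)=\int(t-z)^{-1}\mu_v(\dd t)$, and put $\mu:=\sum_v\mu_v$. Let $\zeta_i(z)$ be the diagonal Green function, at its root $i_+$, of the branch which lies behind the edge $i$. For $\Im z>0$, the Schur complement formula gives
\begin{equation}\label{eq:rec}
\frac1{\zeta_i}=q_{i_+}-z-\sum_{j:\,i\to j}|p_j|^2\zeta_j,\qquad
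\frac1{g_v}=q_v-z-\sum_{j:\,j_-=v}|p_j|^2\zeta_j .
\end{equation}
The \emph{bulk} $\mathcal B$ is the open set of $E\in\R$ near which all $\zeta_i$ extend continuously to the real axis, with $\Im\zeta_i(E)>0$. The following essentially known fact (see \cite{ABS,AS}) is proved in Appendix~\ref{app:bulk}.

\begin{lemma}[The bulk]\label{lem:bulk}
The set $\mathcal B$ contains all but finitely many points of the spectrum of $H_{\mathsf T}$. On $\mathcal B$, the measure $\mu$ has a positive continuous density $\rho$.
\end{lemma}

\subsection{Local law and rigidity}

\begin{theorem}[Local law]\label{thm:main}
Let Assumption~\ref{ass} hold and let $I\subset\mathcal B$ be a compact interval. Then for all $N\ge2$ and $t\ge0$,
\begin{equation}\label{eq:count}
\P\Big(\sup_{E\in I}\big|\cN(E)-N\mu((-\infty,E])\big|>C\log N+t\Big)\le e^{-ct}.
\end{equation}
Moreover, for every $D>0$ there is $C_D$ such that, with probability at least $1-N^{-D}$,
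\begin{equation}\label{eq:ll}
\Big|\frac1N\Tr(H-z)^{-1}-\sum_vg_v(z)\Big|\le\frac{C_D\log N}{N\eta}
\end{equation}
for all $z=E+\ii\eta$ with $E\in I$ and $N^{-1}\le\eta\le1$.
\end{theorem}

Define the quantiles $\gamma_k:=\inf\{E:N\mu((-\infty,E])\ge k\}$.

\begin{corollary}[Rigidity]\label{cor:rig}
In the setting of Theorem~\ref{thm:main}, with probability at least $1-N^{-D}$,
\[
|\lambda_k-\gamma_k|\le C_D\frac{\log N}N\qquad\text{for all $k$ with }\gamma_k\in I .
\]
\end{corollary}

We compare this with earlier results. For random $d$-regular graphs, \cite{HMY1} gives $|\lambda_k-\gamma_k|\le N^{-1+\epsilon}$ in the bulk, for any fixed $\epsilon>0$. That work also covers the spectral edges, which we do not. In the bulk, our estimate replaces $N^\epsilon$ by $\log N$, holds with an arbitrarily small polynomial failure probability, and applies to every base graph in Assumption~\ref{ass}. The dense analogue of a lift is a polynomial in Wigner matrices. There, local laws were proved under stability assumptions in \cite{EKN}, and bulk universality was recently obtained in \cite{GHW} by means of \cite{BH}.

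\subsection{Gaussian fluctuations}
Set $\beta=1$ if the product of the weights $p_i$ along every closed walk in $\mathsf G$ is real, and $\beta=2$ otherwise. Let
\[
\sigma_N^2:=\frac{\log N}{\beta\pi^2}.
\]

\begin{theorem}[Central limit theorem]\label{thm:clt}
Let Assumption~\ref{ass} hold. There is a finite set $\mathcal S\subset\mathcal B$ with the following property. Let $I\subset\mathcal B\setminus\mathcal S$ be a compact interval, and let $E=E_N\in I$ and $k=k_N$ with $\gamma_k\in I$. Then each of
\begin{equation}
\frac{\cN(E)-N\mu((-\infty,E])}{\sigma_N}\qquad\text{and}\qquad\frac{N\rho(\gamma_k)(\lambda_k-\gamma_k)}{\sigma_N}
\end{equation}
converges in distribution to a standard Gaussian variable.
\end{theorem}

\begin{remark}
We add three comments.
\begin{itemize}
\item[(a)] [Exceptional energies] The set $\mathcal S$ is explicit, see Lemma~\ref{lem:init}. It cannot be omitted. If $\mathsf G$ is regular and bipartite with $p\equiv1$ and $q\equiv0$, then $\cN(0)-N\mu((-\infty,0])=\frac12\dim\ker H\ge0$ by symmetry. Theorem~\ref{thm:main} has no exceptional energies in $\mathcal B$.
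\item[(b)] [Smooth statistics] At fixed degree, smooth linear statistics of random regular graphs are governed by short cycles and are not Gaussian \cite{DJPP}. For the counting function, the random matrix contribution dominates.
\item[(c)] [Optimality] By Theorem~\ref{thm:clt}, the error in \eqref{eq:count} cannot be smaller than $\sqrt{\log N}$, even at a single energy. We expect $\log N$ to be the true order of the supremum, but we do not prove a matching lower bound.
\end{itemize}
\end{remark}

\section{Consequences of the local law and further results}

\begin{proof}[Proof of Corollary~\ref{cor:rig}]
Apply \eqref{eq:count} on a slightly larger interval, on which $\rho\ge c$. For $\delta=C_DN^{-1}\log N$ with $C_D$ large, we get $\cN(\gamma_k-\delta)<k\le\cN(\gamma_k+\delta)$ for all $\gamma_k\in I$. Bounded values of $N$ are covered by increasing $C_D$.
\end{proof}

In particular, with the same probability, all gaps between eigenvalues in $I$ are $O(N^{-1}\log N)$, and all multiplicities in $I$ are $O(\log N)$.

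\subsection{Uniform random regular graphs}
The lifts of a single vertex with loops form the permutation model of regular graphs. The uniform model is not a lift, but the same flow applies to it; see Appendix~\ref{app:reg}.

\begin{theorem}\label{thm:reg}
Fix $d\ge3$, and let $H$ be the adjacency matrix of a uniformly random simple $d$-regular graph on $N$ vertices. Let $\mu$ be the Kesten--McKay law. Then Theorem~\ref{thm:main}, Corollary~\ref{cor:rig} and Theorem~\ref{thm:clt} hold with $\mathcal B=(-2\sqrt{d-1},2\sqrt{d-1})$, $\beta=1$ and $\mathcal S=\emptyset$, and with $\sum_vg_v$ replaced by the Stieltjes transform of $\mu$.
\end{theorem}

\subsection{Further questions}
Our constants deteriorate at the band edges, and we prove no optimal estimate there. We also make no claim about individual eigenvectors, since a rejected step may change an eigenvector completely, although it barely affects the counting function.

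\section{Local law proof: The gluing flow}\label{sec:flow}

Fix a compact interval $I'\subset\mathcal B$ which contains $I$ in its interior, and fix
\[
z=E+\ii\eta\in\mathbb D:=\{E\in I',\ 0<\eta\le2\}.
\]
All estimates below are uniform in $z\in\mathbb D$. In particular, they do not deteriorate as $\eta\downarrow0$. Define
\begin{equation}
s_i:=|p_i|^2\Im\zeta_i,\qquad\kappa_i:=1-|p_i|^2\zeta_i\zeta_{\bar i},\qquad b_i=b_{\bar i}:=(|p_i|\kappa_i)^{1/2},\qquad w_i:=s_i/|b_i|^2,
\end{equation}
with any choice of the square root. By \eqref{eq:rec} we have $g_{i_-}^{-1}=\zeta_{\bar i}^{-1}-|p_i|^2\zeta_i$, and hence
\begin{equation}\label{eq:id}
g_{i_-}=\frac{\zeta_{\bar i}}{\kappa_i},\qquad\Im g_{i_-}-s_i|g_{i_-}|^2=\frac{\Im\zeta_{\bar i}}{|\kappa_i|^2}=\frac{w_{\bar i}}{|b_i|^2}.
\end{equation}
On $\mathbb D$, all of $|g_v|$, $|\zeta_i|$, $s_i$, $|\kappa_i|$ and $w_i$ are $\sim1$. We use two $\mathcal I\times\mathcal I$ matrices $\sigma$ and $\Delta$, whose nonzero entries are
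\[
\sigma_{i\bar i}=p_i/|p_i|,\qquad\Delta_{ii}=|p_i|^2\zeta_i,\qquad\Delta_{i\bar i}=p_i .
\]
Note that $\sigma=\sigma^*=\sigma^{-1}$ and $\Im\Delta=\diag(s_i)$. Inverting the $2\times2$ blocks and using \eqref{eq:id}, we find
\begin{equation}\label{eq:Dinv}
\Delta^{-1}=-\diag(g_{i_-})+b^{-1}\sigma b^{-1},\qquad b:=\diag(b_i).
\end{equation}

\subsection{Setting up the flow}
A \emph{port} of type $i$ is a pair $a=(i,\alpha)$ with $\alpha\in[N]$. It sits at the vertex $v(a)=(i_-,\alpha)$. For such a port we write $s_a=s_i$, $w_{\bar a}=w_{\bar i}$, $g_a=g_{i_-}$, and so on.

Time $n$ runs \emph{downwards} from $N$ to $0$. At time $n$ there is a set $\cP_n=\bigcup_i\cP_{n,i}$ of \emph{open} ports, with $n$ ports of each type. Step $n$ leads from time $n$ to time $n-1$. In this step we choose $\ba=(a_i)_{i\in\mathcal I}$, with $a_i\in\cP_{n,i}$ independent and uniform. We declare $a_i$ and $a_{\bar i}$ to be the two ends of an edge of the lift, and we remove these ports from $\cP_n$. After $N$ steps we have generated the permutations $\pi_i$ with the correct law. Let $\cF_n$ denote the information available at time $n$, and let $\E_n=\E[\,\cdot\,|\cF_n]$.

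Along with the lift we construct matrices $\cH_n$ on $\C^{\mathsf V\times[N]}$, starting from the diagonal matrix $\cH_N$ with entries $1/g_v$. Given $\cH_n$, let $R=\cH_n^{-1}$ and define the matrix $G=G_n$ on the open ports by
\begin{equation}\label{eq:G}
G_{ac}:=-b_ab_c\big(R_{v(a)v(c)}-g_a\delta_{ac}\big),\qquad a,c\in\cP_n .
\end{equation}
Here $\delta_{ac}$ compares ports, not vertices. The diagonal of $G_N$ vanishes.

For a matrix $M$ on $\cP_n$ we write $M_{\ba}=(M_{a_ia_j})_{i,j\in\mathcal I}$. Let $\Gamma:=G_{\ba}$, with diagonal part $\Gd$ and off-diagonal part $\God$, and put
\[
\xod:=\max_{i\ne j}|\Gamma_{ij}|,\qquad\xd:=\max_i|\Gamma_{ii}\Gamma_{\bar i\bar i}|,\qquad\xi:=\xod+\xd .
\]
Let $\xi_0$ be a small constant, fixed in Lemma~\ref{lem:glue}. Step $n$ is \emph{accepted} if $\xi\le\xi_0$, and then
\[
\cH_{n-1}:=\cH_n+\iota\Delta\iota^*,\qquad\text{where }\iota e_i:=e_{v(a_i)} .
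\]
Otherwise the step is \emph{rejected}: we put $\cH_{n-1}:=\cH_n$ and call the ports $a_i$ \emph{retired}. Let $\cR_n$ be the number of rejected steps before time $n$, and let $\mathcal T_n$ be the set of open or retired ports. By \eqref{eq:rec},
\begin{equation}\label{eq:Hn}
\cH_n=H^0_n-z-\sum_{a\in\mathcal T_n}|p_a|^2\zeta_a\,e_{v(a)}e_{v(a)}^*,
\end{equation}
where the Hermitian matrix $H_n^0$ consists of the potential and the edges of the accepted steps. In particular $\Im\cH_n<0$, so $\cH_n$ is invertible.

\subsection{Ward identity and gluing formula}

\begin{lemma}[Ward identity]\label{lem:ward}
For every $\mathcal A\subset\mathcal T_n$, the matrix $R_{\mathcal A}=(R_{v(a)v(c)})_{a,c\in\mathcal A}$ satisfies
\begin{equation}\label{eq:ball}
\Im R_{\mathcal A}\ge R_{\mathcal A}^*\diag(s_a)R_{\mathcal A}.
\end{equation}
Consequently $\|R_{\mathcal A}\|+\|G\|\lesssim1$. For $a\in\cP_n$,
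\begin{equation}\label{eq:ward}
\sum_{c\in\cP_n}w_c|G_{ca}|^2=w_{\bar a}+O(|G_{aa}|)-d_a,\qquad
d_a:=|b_a|^2\Big(\eta\|Re_{v(a)}\|^2+\sum_{c\ \rm retired}s_c|R_{v(c)v(a)}|^2\Big)\ge0 .
\end{equation}
The same identity holds for $G_{ac}$, with $R$ replaced by $R^*$ in $d_a$.
\end{lemma}

\begin{proof}
By \eqref{eq:Hn}, $\Im R=R^*\big(\eta+\sum_{c\in\mathcal T_n}s_ce_{v(c)}e_{v(c)}^*\big)R$, and the same holds with $R$ and $R^*$ exchanged on the right. This gives \eqref{eq:ball}, which implies $\|R_{\mathcal A}\|\le1/\min_is_i$. For \eqref{eq:ward}, take the diagonal entry at $v(a)$ and move the term $c=a$ to the other side. Then insert $R_{v(a)v(a)}=g_a+O(|G_{aa}|)$ and use \eqref{eq:id}.
\end{proof}

\begin{lemma}[Gluing formula]\label{lem:glue}
Let $\xi_0$ be sufficiently small. If $\xi\le\xi_0$, then $|\det(1-\sigma\Gamma)-1|\le1/2$. Put $T:=(\sigma-\Gamma)^{-1}$ if the step is accepted, and $T:=0$ otherwise. Then for $a,c\in\cP_{n-1}$,
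\begin{equation}\label{eq:glue}
(G_{n-1})_{ac}=G_{ac}+U_{ac},\qquad U_{ac}:=\sum_{k,l\in\mathcal I}G_{aa_k}T_{kl}G_{a_lc},
\end{equation}
and in both cases
\begin{equation}\label{eq:T}
T=\sigma+\sigma\Gd\sigma+O(\xi),\qquad T=\sigma+\sigma\Gamma\sigma+O(\|\Gamma\|^2).
\end{equation}
\end{lemma}

\begin{proof}
The matrix $(\sigma\Gd)^2$ is diagonal, with entries $\Gamma_{ii}\Gamma_{\bar i\bar i}$. Since $\|\Gamma\|\lesssim1$,
\[
(1-\sigma\Gamma)(1+\sigma\Gd)=1-\sigma\God(1+\sigma\Gd)-(\sigma\Gd)^2=1+O(\xi),\qquad
\det(1\pm\sigma\Gd)=\prod_e(1-\Gamma_{ii}\Gamma_{\bar i\bar i}).
\]
This proves the determinant bound and the first expansion for accepted steps. For rejected steps the first expansion is trivial, because $\xi>\xi_0$. The second expansion is the Neumann series when $\|\Gamma\|$ is small, and it is trivial otherwise, since $\|T\|\lesssim1$. Finally, \eqref{eq:Dinv} gives
\begin{equation}\label{eq:key}
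b\,(\Delta^{-1}+\iota^*R\iota)\,b=\sigma-\Gamma,
\end{equation}
so \eqref{eq:glue} is the Woodbury identity $\cH_{n-1}^{-1}=R-R\iota(\Delta^{-1}+\iota^*R\iota)^{-1}\iota^*R$.
\end{proof}

The identity \eqref{eq:key} is the cancellation which makes this a characteristic flow. The tree values $g_v$ have dropped out, so the leading term $\sigma$ of $T$ has no diagonal. It therefore couples two \emph{independent} ports, and it has almost no mean effect on the diagonal of $G$.

\subsection{The phase of the determinant}
For a matrix $A$ with $\Im A<0$, let $\phi(A)$ be the sum of the arguments of its eigenvalues, each taken in $(-\pi,0)$. Put
\[
h(z):=\phi(H-z)-N\int\arg(t-z)\,\mu(\dd t).
\]
Let $\chi_n$ be the principal argument of $\det(1-\sigma\Gamma)$ if step $n$ is accepted, and let $\chi_n:=0$ otherwise. The next lemma is proved in Appendix~\ref{app:phase}.

\begin{lemma}[Decomposition of the phase]\label{lem:phase}
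For every $0\le n\le N$,
\[
\Big|h(z)-\sum_{l=n+1}^N\chi_l\Big|\lesssim n+\cR_n .
\]
\end{lemma}

\subsection{Control parameters}
We control the diagonal of $G=G_n$ by
\[
Y:=\sum_{a\in\cP_n}|G_{aa}|^2,\qquad X_i:=\sum_{a\in\cP_{n,i}}G_{aa},\qquad Z:=(1+\|X\|_w^2)^{1/2},\qquad V:=Y+\epsilon_0Z .
\]
Here $\|X\|_w^2:=\sum_i(w_i/w_{\bar i})|X_i|^2$, and $\epsilon_0\in(0,1]$ is a constant fixed in Lemma~\ref{lem:diag}. For the off-diagonal entries we use the six monomials
\[
f(x,y)\in\{x,\ x^2,\ xy,\ |x|^2,\ x\bar y,\ |x|^4\}
\]
and the associated $\mathcal I\times\mathcal I$ \emph{kernels}
\begin{equation}
A^f_{ij}:=\frac1n\sum_{a\in\cP_{n,i}}\sum_{c\in\cP_{n,j}}f(G_{ac},G_{ca}),\qquad
\sigma^f_{ij}:=f(\sigma_{ij},\sigma_{ji}),\qquad B^f:=\sigma^fA^f .
\end{equation}
All kernels are bounded, because $\|G\|\lesssim1$. We also set $Q:=n^{-1}\sum_{a,c}|G_{ac}|^4\lesssim\|B^{|x|^4}\|$. A subscript $n$ indicates the time when needed.

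The initial kernels are weighted non-backtracking matrices of the base graph. Let $\bar w:=(w_{\bar i})_i$, and let $\Pi:=w\bar w^T/(\bar w^Tw)$, which is a projection of rank one. The following lemma is proved in Appendix~\ref{app:init}.

\begin{lemma}[Initial kernels]\label{lem:init}
The kernel $B^f_N$ is conjugate, by a diagonal matrix with entries of modulus $\sim1$, to
\[
\mathsf B^f_{ij}(z):=f(-p_i\zeta_i,-\overline{p_i}\zeta_i)\,\mathbf 1(i\to j).
\]
Moreover, the following statements hold.
\begin{itemize}
\item[(i)] $\|(1-B_N^{|x|^4})^{-1}\|\lesssim1$ on $\mathbb D$.
\item[(ii)] The set $\mathcal S$ of $E\in\mathcal B$ at which $1$ is an eigenvalue of $\mathsf B^x$, $\mathsf B^{x^2}$ or $\mathsf B^{xy}$ is finite.
\item[(iii)] At every $E\in\mathcal B$ the matrix $1-B_N^{|x|^2}+\Pi$ is invertible. If $\beta=2$, then so is $1-B_N^{x\bar y}$.
\end{itemize}
\end{lemma}

The main estimate is stated for an arbitrary starting time, which will be needed in Section~\ref{sec:clt}.

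\begin{proposition}[Flow estimate]\label{prop:flow}
Let $1\le n_0\le N$ and $L\ge\max\{1,\log n_0\}$. Condition on $\cF_{n_0}$ and suppose that
\[
V_{n_0}\le L,\qquad\|(1-B^{|x|^4}_{n_0})^{-1}\|\le C_0 .
\]
There is a deterministic time $n_1\le\min\{n_0,CL\}$ such that, with probability at least $1-Ce^{-L}$,
\[
\max_{n_1\le n\le n_0}V_n+\Big|\sum_{n=n_1+1}^{n_0}\chi_n\Big|+(\cR_{n_1}-\cR_{n_0})\le CL .
\]
Here $C$ may also depend on $C_0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $V_N=\epsilon_0\le1$. By Lemma~\ref{lem:init}(i), Proposition~\ref{prop:flow} applies with $n_0=N$. Together with Lemma~\ref{lem:phase} it gives
\begin{equation}\label{eq:h}
\P(|h(z)|>CL)\le Ce^{-L},\qquad z\in\mathbb D,\quad L\ge\max\{1,\log N\}.
\end{equation}
Fix $E\in I$. For given $N$ there are finitely many lifts. We can therefore choose a deterministic $E'>E$ so close to $E$ that no lift has an eigenvalue in $(E,E']$, and then choose $\eta$ so small that
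\begin{equation}\label{eq:hN}
\big|h(E'+\ii\eta)+\pi\big(\cN(E)-N\mu((-\infty,E])\big)\big|\le1\qquad\text{for every lift}.
\end{equation}
Apply \eqref{eq:h} and \eqref{eq:hN} on a grid of mesh at most $1/N$ in $I$. Since $\cN$ is monotone and $\rho$ is bounded on $I$, the supremum in \eqref{eq:count} exceeds $CL$ with probability at most $CNe^{-L}$. This proves \eqref{eq:count}.

The function $h$ is harmonic, and $|\nabla h|=|\Tr(H-z)^{-1}-N\sum_vg_v|\lesssim N/\eta$. By \eqref{eq:h} on a grid of mesh $N^{-2}$, with probability at least $1-N^{-D}$ we have $|h|\le C_D\log N$ on all of $\mathbb D\cap\{\eta\ge1/(2N)\}$. The gradient estimate for harmonic functions on discs of radius $c\eta$ now gives \eqref{eq:ll}.
\end{proof}

\section{Characteristic flow: Proof of Proposition \ref{prop:flow}}

We first estimate a single step. Let $n\ge2$, and write $\delta Y=Y_{n-1}-Y_n$, and similarly for other quantities. The ports $a_i$ are independent and uniform. Hence, for any $\cF_n$-measurable matrix $M$ on $\cP_n$, any $i\ne j$ and any $l$,
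\begin{equation}\label{eq:samp}
|\E_nM_{a_ia_j}|\le\frac{\|M\|}n,\qquad
\E_n\big[|M_{a_ia_j}|^2\,\big|\,a_l\big]\le\frac{\|M\|^2}n,\qquad
\E_n\|M_{\ba}\|^2\lesssim\frac{\|M\|_{\rm hs}^2}n .
\end{equation}
Since $Y\lesssim n$, we get in particular
\begin{equation}\label{eq:mom}
\E_n\|\Gd\|^2\le\frac Yn,\qquad\E_n\xi^2\lesssim\frac1n+\frac{Y^2}{n^2},\qquad\E_n\|\Gamma\|^2\lesssim\frac{1+Y}n .
\end{equation}
We also use $|X|^2\lesssim nY$, and the fact that all rows and columns of $G$ have bounded $\ell^2$-norm. The projection onto $\cP_{n,i}$ is denoted by $P_i$.

\subsection{Diagonal entries}

\begin{lemma}\label{lem:diag}
If $\epsilon_0$ is small enough, then $|\delta V|\lesssim1$, $\E_n|\delta V|^2\lesssim(1+Y)/n$, and
\begin{equation}\label{eq:dV}
\E_n\delta V\le-\frac Y{4n}-\frac{\epsilon_0\vartheta Z}n+C\frac{1+QY}n+C\frac{V^2}{n^2},\qquad\vartheta:=\big(1-C\|A^{xy}\|\big)_+ .
\end{equation}
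\end{lemma}

\begin{proof}
\emph{The sum of squares.} Let $M:=G\diag(\overline{G_{cc}})G$, so that $\|M\|\lesssim1$ and $\|M\|_{\rm hs}^2\lesssim Y$. By \eqref{eq:glue},
\begin{equation}\label{eq:dY}
\delta Y=-\sum_i|\Gamma_{ii}|^2+2\Re\Tr\big[T\big(M_{\ba}-\Gamma\,\overline{\Gd}\,\Gamma\big)\big]+\sum_{c\in\cP_{n-1}}|U_{cc}|^2 .
\end{equation}
The first term has mean $-Y/n$.

By \eqref{eq:T} we have $T_{kk}=\Gamma_{\bar k\bar k}+O(\xi)$. The last term of \eqref{eq:dY} is therefore at most a constant times
\[
\sum_{k\ne l}\sum_c|G_{ca_k}|^2|G_{a_lc}|^2+\sum_k|\Gamma_{\bar k\bar k}|^2\sum_c|G_{ca_k}G_{a_kc}|^2+\xi^2 .
\]
This is bounded, and by independence its mean is $\lesssim(1+QY)/n+Y^2/n^2$.

For the middle term, note that $\Gamma\overline{\Gd}\Gamma=\Gd\overline{\Gd}\Gd+O(\xi\|\Gd\|)$ and $T_{kk}\Gamma_{kk}=O(\xi)$. Thus the trace in \eqref{eq:dY} equals
\[
\Tr\sigma M_{\ba}+\sum_k\Gamma_{\bar k\bar k}M_{a_ka_k}+O\big(\xi\|\Gd\|+\xi\|M_{\ba}\|\big).
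\]
By \eqref{eq:samp} and \eqref{eq:mom}, the means of these three terms are bounded by constants times
\[
\frac1n,\qquad\frac{|X|}n\Big(\frac Yn\Big)^{1/2},\qquad\Big(\frac1n+\frac{Y^2}{n^2}\Big)^{1/2}\Big(\frac Yn\Big)^{1/2},
\]
respectively. Young's inequality gives
\begin{equation}\label{eq:EY}
\E_n\delta Y\le-\frac Y{2n}+C\frac{1+QY}n+C\frac{Y^2+|X|^2}{n^2}.
\end{equation}
Also $|\delta Y|\lesssim\|\Gd\|+\|M_{\ba}\|+\sum_c|U_{cc}|^2$. So $|\delta Y|\lesssim1$ and $\E_n|\delta Y|^2\lesssim(1+Y)/n$.

\emph{The traces.} Let $M^i:=GP_iG$. By \eqref{eq:glue} and the second expansion in \eqref{eq:T},
\[
\delta X_i=-\Gamma_{ii}+\Tr\sigma M^i_{\ba}+\Tr\big[\sigma\God\sigma M^i_{\ba}\big]+\sum_j\Gamma_{\bar j\bar j}M^i_{a_ja_j}+O(\|\Gamma\|^2).
\]
The two traces contain only off-diagonal entries of $\Gamma$ and $M^i_{\ba}$, so their means are $O(1/n)$. Hence $|\delta X|\lesssim1$, $\E_n|\delta X|^2\lesssim(1+Y)/n$, and
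\[
\E_nX_{n-1}=X+\frac1n(\mathcal LX-X)+O\Big(\frac{1+Y}n\Big),\qquad(\mathcal LX)_i:=\sum_jA^{xy}_{ij}X_{\bar j}.
\]
The matrix $A^{xy}$ is symmetric. By $2|G_{ac}G_{ca}|\le|G_{ac}|^2+|G_{ca}|^2$ and the Ward identity \eqref{eq:ward},
\[
\sum_j|A^{xy}_{ij}|w_j\le(1+\epsilon)w_{\bar i},\qquad\epsilon=C(Y/n)^{1/2}.
\]
Using this bound twice, together with the Cauchy--Schwarz inequality, we obtain
\[
\|\mathcal LX\|_w^2\le(1+\epsilon)\sum_{i,j}w_i|A^{xy}_{ij}|\frac{|X_{\bar j}|^2}{w_j}\le(1+\epsilon)^2\|X\|_w^2 .
\]
Trivially, we also have $\|\mathcal LX\|_w\le C\|A^{xy}\|\,\|X\|_w$. Since $\epsilon|X|\lesssim Y$, it follows that
\[
\|\E_nX_{n-1}\|_w\le\Big(1-\frac\vartheta n\Big)\|X\|_w+C\frac{1+Y}n .
\]
By Jensen's inequality, $\E_nZ_{n-1}\le(1+\|\E_nX_{n-1}\|_w^2)^{1/2}+\E_n\|\delta X\|_w^2$. Since $u\mapsto(1+u^2)^{1/2}$ is convex and $1$-Lipschitz, we get
\[
\E_n\delta Z\le-\frac{\vartheta Z}n+C\frac{1+Y}n .
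\]
Multiply this by $\epsilon_0=1/(4C)$ and add \eqref{eq:EY}. As $|\delta Z|\le\|\delta X\|_w$, all claims follow.
\end{proof}

\subsection{Off-diagonal entries}
The damping $-Y/4n$ in \eqref{eq:dV} wins once $Q$ is small, that is, once the rows of $G$ have spread out. We show that all kernels follow the same Riccati equation.

\begin{lemma}\label{lem:ker}
For each of the six monomials, the kernel $B=B^f$ satisfies
\[
B_{n-1}-B_n=\frac1n\big(B_n^2-B_n+\mathcal M_n+\mathcal Z_n\big),
\]
where $\E_n\mathcal M_n=0$, $\E_n\|\mathcal M_n\|^2\lesssim1$ and $\E_n\|\mathcal Z_n\|\lesssim((1+Y)/n)^{1/2}$. For $f\ne x$, we also have $\|B_{n-1}-B_n\|\lesssim1/n$.
\end{lemma}

\begin{proof}
Write $A=A^f$ and $F=nA_{ij}$. Call a random variable \emph{negligible} if its conditional $L^1$-norm is $\lesssim((1+Y)/n)^{1/2}$. Thus $\|\Gamma\|$ is negligible, and so is an off-diagonal entry $M_{a_ka_l}$ of a bounded $\cF_n$-measurable matrix. Since $(n-1)\,\delta A_{ij}=\delta F+A_{ij}$, it suffices to write $\delta F$ as a negligible variable plus a term with bounded second moment and with mean
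\begin{equation}\label{eq:ric}
-2A_{ij}+(A\sigma^fA)_{ij}.
\end{equation}
For $f\ne x$, all terms below are bounded, which gives the last claim.

\emph{The case $f\ne x$.} Removing the row $a_i$ and the column $a_j$ from the sum defining $F$ contributes a bounded term with mean $-2A_{ij}$, and an $O(\|\Gamma\|)$ correction for the entry removed twice. It remains to compute the effect of adding $U$. We extend $U$ to $\cP_n$ by \eqref{eq:glue}. Then
\begin{equation}\label{eq:U}
U=\sum_kU^k+O_{\rm hs}(\|\Gamma\|),\qquad U^k_{ac}:=G_{aa_k}\sigma_{k\bar k}G_{a_{\bar k}c},\qquad\|U^k\|_{\rm hs}\lesssim1 .
\end{equation}
Deleting the coordinates $\ba$ changes the vectors $G_{\cdot a_k}$ and $G_{a_k\cdot}$ only by $O(\|\Gamma\|)$. So in the terms below we may sum over $\cP_n$ instead of $\cP_{n-1}$. We expand $f$ and sort the terms by their degree in $U$.

The linear terms have the form $\Tr UM$, or its complex conjugate, for an $\cF_n$-measurable $M$ with $\|M\|\lesssim1$. For quadratic $f$ this is clear. For $f=|x|^4$ the entries of $M$ have modulus at most $|G_{ac}|^3$, and the bound follows from Schur's test. Now $\Tr UM=\Tr[\sigma(GMG)_{\ba}]+O(\|\Gamma\|)$ is negligible.

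Mixed terms of higher degree occur only for $f=|x|^4$. They are bounded by
\[
C\sum_{a,c}|G_{ac}||U_{ac}|^2\lesssim\|\Gamma\|+\sum_k\Big(\sum_{a,c}|G_{ac}|^2|U^k_{ac}|^2\Big)^{1/2}.
\]
This is negligible, because $\E_n|U^k_{ac}|^2\lesssim n^{-2}$ and $\|G\|_{\rm hs}^2\lesssim n$.

Finally, we claim that up to negligible errors the term of top degree equals
\[
\sum_k\sum_{a\in\cP_{n,i}}\sum_{c\in\cP_{n,j}}f\big(U^k_{ac},U^{\bar k}_{ca}\big).
\]
By \eqref{eq:U}, we only have to consider the cross terms between two indices $k\ne l$. For quadratic $f$, the sum over $a$ in such a term is an off-diagonal entry, at the ports $a_k$ and $a_l$, of a bounded matrix such as $G^*P_iG$ or $\overline GP_iG$. The sum over $c$ is bounded. For $f=|x|^4$, the cross terms are at most
\[
C\sum_{a,c}|U^k_{ac}|^2|U^l_{ac}|\lesssim\Big(\sum_a|G_{aa_k}|^2|G_{aa_l}|^2\Big)^{1/2},
\]
whose mean is $\lesssim n^{-1/2}$. This proves the claim. Since $f$ is multiplicative,
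\[
f\big(U^k_{ac},U^{\bar k}_{ca}\big)=f(G_{aa_k},G_{a_ka})\,\sigma^f_{k\bar k}\,f(G_{a_{\bar k}c},G_{ca_{\bar k}}).
\]
By the independence of $a_k$ and $a_{\bar k}$, the mean of the top degree term is $(A\sigma^fA)_{ij}$.

\emph{The case $f=x$.} Put $u_k=\sum_{a\in\cP_{n,i}}G_{aa_k}$ and $u'_l=\sum_{c\in\cP_{n,j}}G_{a_lc}$. These variables have bounded second moments, since $\|G\|\lesssim1$. We have
\[
\delta F=-u_j-u'_i+\Gamma_{ij}+\sum_{k,l}(u_k-\Gamma_{ik})T_{kl}(u'_l-\Gamma_{lj}).
\]
The main term $-u_j-u_i'+\sum_ku_k\sigma_{k\bar k}u'_{\bar k}$ has mean \eqref{eq:ric} and a bounded second moment. The errors $\|\Gamma\|(1+|u|+|u'|)$, and $\|\Gamma\||u_k||u'_l|$ for $k\ne l$, are negligible by the Cauchy--Schwarz inequality. For the remaining error $|T_{kk}||u_ku'_k|$, we condition on $a_k$. Then $|T_{kk}|\lesssim\xod+\max_{l\ne k}|\Gamma_{ll}|$ has conditional mean $\lesssim((1+Y)/n)^{1/2}$, by \eqref{eq:samp}.
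\end{proof}

The following deterministic stability statement is proved in Appendix~\ref{app:ric}.

\begin{lemma}[Riccati equation]\label{lem:ric}
For every $C_0\ge1$ there are $c,C>0$ with the following property. Let $\Lambda\ge1$ and $h_n:=(\Lambda/n)^{1/4}$, and assume $h_{n_1}\le c$. Let $B_n$, $n_1\le n\le n_0$, be $m\times m$ matrices such that $\|B_n\|\le C_0$, $\|(1-B_{n_0})^{-1}\|\le C_0$, and
\[
\cE_n:=B_n-B_{n_0}-\sum_{l=n+1}^{n_0}\frac{B_l^2-B_l}l\qquad\text{satisfies}\qquad\|\cE_n\|\le h_n .
\]
Then $\|B_n\|\le C((n/n_0)^{1/2}+h_n)$ for $n_1\le n\le n_0$.
\end{lemma}

\subsection{Closing the estimates}
We now prove Proposition~\ref{prop:flow}. Let $C_1$ be a large constant, chosen at the end. No other constant in this proof depends on it. Put $n_1:=\min\{n_0,\lceil C_1^2L\rceil\}$. We may assume that $n_1<n_0$, since otherwise there is nothing to prove.

Let $B=B^{|x|^4}$. The martingale $\mathfrak M_n:=\sum_{l=n+1}^{n_0}(B_{l-1}-\E_lB_{l-1})$ has increments $O(1/l)$. By Azuma's inequality and $n_0\le e^L$, with probability at least $1-Ce^{-L}$,
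\begin{equation}\label{eq:az}
\|\mathfrak M_n\|\le C(L/n)^{1/2}\qquad\text{for all }n_1\le n\le n_0 .
\end{equation}
Let $\tau$ be the first, that is the largest, time $n\le n_0$ at which $n=n_1$, or $V_n>C_1L$, or the inequality in \eqref{eq:az} fails. For $n>\tau$, Lemma~\ref{lem:ker} gives
\[
\|\cE_n\|\le C(C_1L/n)^{1/2}\le(C_1L/n)^{1/4},
\]
where we used $C_1L/n\le1/C_1$ and that $C_1$ is large. Lemma~\ref{lem:ric} with $\Lambda=C_1L$ yields
\[
Q_n\lesssim(n/n_0)^{1/2}+C_1^{-1/4},\qquad n>\tau .
\]
We insert this into \eqref{eq:dV}. For $n>\tau$ and $C_1$ large,
\[
\E_n\delta V\le-\frac{Y_n}{8n}+\frac{C}{(nn_0)^{1/2}}V_n+\epsilon_n,\qquad\epsilon_n:=\frac Cn+\frac{CC_1^2L^2}{n^2}.
\]
Note that $\sum_{n=n_1+1}^{n_0}\epsilon_n\le CL$, with $C$ independent of $C_1$. Define weights by $\omega_{n_0}=1$ and $\omega_n=\omega_{n-1}(1+C(nn_0)^{-1/2})$. Then $c\le\omega_n\le1$. Put
\[
W_n:=\omega_nV_n+\sum_{l=n+1}^{n_0}\omega_{l-1}\Big(\frac{Y_l}{16l}-2\epsilon_l\Big).
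\]
For a bounded random variable $u$ and $0<\theta\le1$ we have $\E e^{\theta u}\le\exp(\theta\E u+C\theta^2\E u^2)$. By the variance bound in Lemma~\ref{lem:diag}, there is thus a constant $\theta>0$ such that $\exp(\theta W_n)$, stopped at $\tau$, is a supermartingale. By the maximal inequality, $W_n\le L+L/\theta$ for all $n\ge\tau$ with probability at least $1-e^{-L}$. On this event,
\begin{equation}\label{eq:VY}
V_n+\sum_{l=n+1}^{n_0}\frac{1+Y_l}l\le C_2L,\qquad\tau\le n\le n_0,
\end{equation}
where $C_2$ does not depend on $C_1$. We choose $C_1>C_2$. Then \eqref{eq:az} and \eqref{eq:VY} force $\tau=n_1$.

It remains to sum the phases and the rejections. Whether or not the step is accepted,
\[
\chi_n=-\Im\Tr\sigma\Gamma+O(\|\Gamma\|^2),\qquad\mathbf 1(\text{step $n$ is rejected})\lesssim\|\Gamma\|^2 .
\]
Let $u_n$ be $\chi_n$, $-\chi_n$, or this indicator. By \eqref{eq:samp} and \eqref{eq:mom}, $\E_ne^{u_n}\le\exp(C(1+Y_n)/n)$. Markov's inequality gives
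\[
\sum_{n=n_1+1}^{n_0}u_n\le L+C\sum_{n=n_1+1}^{n_0}\frac{1+Y_n}n
\]
with probability at least $1-e^{-L}$. Together with \eqref{eq:VY}, this proves Proposition~\ref{prop:flow}. \qed

\section{Gaussian fluctuations: Proof of Theorem \ref{thm:clt}}\label{sec:clt}

Let $\mathcal S$ be the set from Lemma~\ref{lem:init}, and take $I'\subset\mathcal B\setminus\mathcal S$. If $\beta=1$, a diagonal gauge transformation makes all weights real, and we assume that this has been done. Then $G=G^T$, so that $B^{x\bar y}=B^{|x|^2}$.

We choose $z=E'+\ii\eta$ as in \eqref{eq:hN}. By decreasing $\eta$, we may also assume that $\eta\le1/N$ and
\begin{equation}\label{eq:eta}
\eta\|Re_{v(a)}\|^2+\eta\|R^*e_{v(a)}\|^2\le1/N
\end{equation}
for each of the finitely many matrices $\cH(z)$ of the form \eqref{eq:Hn} and each $a\in\mathcal T_n$. Indeed, a vector $\psi\in\ker\cH(E')$ satisfies $\Im\langle\psi,\cH(E')\psi\rangle=0$, so it vanishes at all the vertices $v(a)$. It is therefore an eigenvector of both $\cH(z)$ and $\cH(z)^*$, for every $\eta$. The orthogonal complement of this kernel is invariant and contains $e_{v(a)}$, and on it the inverse of $\cH(z)$ stays bounded as $\eta\downarrow0$.

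By \eqref{eq:hN}, we have to show that $h(z)$ is asymptotically a centered Gaussian with variance $\beta^{-1}\log N$. Put
\[
n_2:=\lceil(\log N)^8\rceil,\qquad r_n:=(n/N)^{1/2}+n^{-1/4},\qquad\text{so that}\qquad\sum_{n\le N}\frac{r_n^{1/2}}n\lesssim1 .
\]

\subsection{Convergence of the kernels}
Let $\widehat B^f:=B^f-\Pi$ for $f=|x|^2$, and also for $f=x\bar y$ if $\beta=1$. In all other cases let $\widehat B^f:=B^f$. We claim that, with probability $1-o(1)$,
\begin{equation}\label{eq:good}
V_n+\cR_n\le C\log N,\qquad\max_f\|\widehat B_n^f\|\le Cr_n\qquad\text{for all }n_2\le n\le N .
\end{equation}
The first bound is Proposition~\ref{prop:flow} with $L=\log N$. We stop the process if it fails, so that $V_n+\cR_n\lesssim n^{1/8}$.

For $B=B^{|x|^2}$, average \eqref{eq:ward} and its transposed version over the ports of one type. By \eqref{eq:eta} and $\|R_{\mathcal T_n}\|\lesssim1$, the average of $d_a$ is $\lesssim(1+\cR_n)/n$. Thus $Bw=w$ and $\bar w^TB=\bar w^T$, up to errors $O(n^{-7/16})$. Consequently
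\[
B^2-B=\widehat B^2-\widehat B+\Pi\widehat B+\widehat B\Pi=\widehat B^2-\widehat B+O(n^{-7/16}).
\]
So every $\widehat B^f$ satisfies the equation of Lemma~\ref{lem:ker}, with $\E_n\|\mathcal Z_n\|\lesssim n^{-7/16}$. Let $\cE_n$ be the corresponding error in Lemma~\ref{lem:ric}, with $n_0=N$. Doob's inequality gives
\[
\E\max_{l\ge n}\|\cE_l\|\lesssim n^{-7/16}.
\]
By Markov's inequality and a union bound over dyadic $n$, we have $\|\cE_n\|\le n^{-1/4}$ for all $n\ge n_2$, with probability $1-o(1)$. By Lemma~\ref{lem:init} and continuity in $z$, the matrices $1-\widehat B_N^f$ have bounded inverses. Lemma~\ref{lem:ric} with $\Lambda=1$ now proves \eqref{eq:good}.

From now on we stop the process if \eqref{eq:good} fails. Before this happens, $Q\lesssim r_n$ and $\|A^{xy}\|\lesssim r_n$.

\subsection{The steps $n>n_2$}
Put $T_0=(\sigma-\Gd)^{-1}$. On an accepted step,
\[
\det(1-\sigma\Gamma)=\det(1-T_0\God)\prod_e(1-\Gamma_{ii}\Gamma_{\bar i\bar i}),\qquad T_0=\sigma+\sigma\Gd\sigma+O(\xd).
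\]
We expand the logarithm and use $\Tr[\sigma\Gd\sigma\God]=0$. This gives
\[
\chi_n=-\Im S_n-\Im S'_n+O(\Theta_n),
\]
where
\[
S_n:=\Tr\sigma\God,\qquad S'_n:=\frac12\Tr(\sigma\God)^2+\sum_e\Gamma_{ii}\Gamma_{\bar i\bar i},\qquad\Theta_n:=\xod^2\|\Gamma\|+\xd\xi .
\]
On a rejected step we have $\Theta_n\gtrsim1$, so the same formula holds.

We have $\E_n\xod^4\lesssim Q/n$ and $\E_n\xd^2\lesssim Y^2/n^2$. By \eqref{eq:samp} we also have $\E_n\xod^2\|\Gd\|\lesssim Y^{1/2}n^{-3/2}$. Therefore
\begin{equation}\label{eq:Theta}
\E_n\Theta_n\lesssim\frac{Q^{1/2}}n+\frac{1+Y}{n^{3/2}}+\frac{Y^2}{n^2}\lesssim\frac{r_n^{1/2}}n,\qquad\E_n|S'_n|^2\lesssim\frac{r_n}n .
\end{equation}
To compute the means, write $S_n=\sum_i\ell_i$ with $\ell_i:=\sigma_{i\bar i}\Gamma_{\bar ii}$. By the definition of the kernels,
\begin{equation}\label{eq:ell}
\E_nf(\ell_i,\ell_{\bar i})=\frac1nB^f_{ii}.
\end{equation}
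The trace $\Tr(\sigma\God)^2$ is $\sum_i\ell_i^2$ plus products of two entries of $\Gamma$ which involve four different types. The means of these products are $O(n^{-2})$. Hence
\begin{equation}\label{eq:means}
|\E_nS_n|+|\E_nS'_n|\lesssim\frac{\|B^x\|+\|B^{x^2}\|}n+\frac{1+|X|^2}{n^2}\lesssim\frac{r_n}n .
\end{equation}
By \eqref{eq:Theta} and \eqref{eq:means}, $\cR_{n_2}=O_\P(1)$ and
\begin{equation}\label{eq:mart}
\sum_{n>n_2}\chi_n=-\sum_{n>n_2}\Im(S_n-\E_nS_n)+O_\P(1).
\end{equation}
The variables $\ell_i$ which belong to different edges are independent. Thus \eqref{eq:ell}, \eqref{eq:good} and $\Tr\Pi=1$ give
\begin{align*}
\E_n|S_n|^2&=\frac{\Tr B^{|x|^2}+\Tr B^{x\bar y}}n+O(n^{-2})=\frac2{\beta n}+O\Big(\frac{r_n}n\Big),\\
\E_nS_n^2&=\frac{\Tr B^{x^2}+\Tr B^{xy}}n+O(n^{-2})=O\Big(\frac{r_n}n\Big).
\end{align*}
So the conditional variance of $\Im S_n$ is $1/(\beta n)+O(r_n/n)$. The martingale in \eqref{eq:mart} has bounded increments, and with probability $1-o(1)$ its predictable variation is $\beta^{-1}\log N+O(\log\log N)$. By the martingale central limit theorem \cite[Corollary 3.1]{HH}, the sum \eqref{eq:mart} divided by $(\beta^{-1}\log N)^{1/2}$ converges to a standard Gaussian variable.

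\subsection{The steps $n\le n_2$}
For $n>n_2$ and before stopping, \eqref{eq:dV} implies
\[
\E_nV_{n-1}\le\Big(1-\frac1{4n}+\frac{Cr_n}n\Big)V_n+\frac Cn .
\]
Iterate this bound, using $\sum_nr_n/n\lesssim1$ and $\sum_{n>n_2}n^{-1}(n_2/n)^{1/4}\lesssim1$. We obtain $V_{n_2}=O_\P(1)$. Moreover, $\|B_{n_2}^{|x|^4}\|\le1/2$ on the event \eqref{eq:good}. So, with probability $1-o(1)$, we may apply Proposition~\ref{prop:flow} once more, now with $n_0=n_2$ and $L=(\log N)^{1/4}$. By Lemma~\ref{lem:phase},
\[
h(z)=\sum_{n>n_2}\chi_n+O_\P\big((\log N)^{1/4}\big).
\]
This proves the central limit theorem for $\cN(E)$.

For the eigenvalues, fix $u\in\R$ and put $E=\gamma_k+u\sigma_N/(N\rho(\gamma_k))$. Then $\{\lambda_k\le E\}=\{\cN(E)\ge k\}$ and $N\mu((-\infty,E])=k+(u+o(1))\sigma_N$. The claim follows from the result for $\cN$ on a slightly larger interval. \qed

\appendix

\section{Additional technical results and proofs}

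\subsection{Proof of Lemma \ref{lem:bulk}}\label{app:bulk}
The functions $\zeta_i$ and $g_v$ depend only on $q$ and $|p|$, and they are algebraic functions of $z$ \cite{Ao,ABS}. Outside a finite subset of $\R$ they therefore continue analytically across the real axis and do not vanish. Taking imaginary parts in \eqref{eq:rec} gives
\begin{equation}\label{eq:s}
s_i=|p_i\zeta_i|^2\Big(\eta+\sum_{j:\,i\to j}s_j\Big),\qquad\Im g_v=|g_v|^2\Big(\eta+\sum_{j:\,j_-=v}s_j\Big).
\end{equation}
At $\eta=0$, irreducibility shows that the $s_i$ are either all positive or all zero. On each interval between two exceptional points, $s_i(E)$ is an analytic algebraic function. Either it vanishes identically, and then the interval contains no spectrum, or it has finitely many zeros. On $\mathcal B$ the functions $g_v$ are continuous with $\Im g_v>0$, by \eqref{eq:rec}. \qed

\subsection{Proof of Lemma \ref{lem:phase}}\label{app:phase}
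We first record a rank bound. If $\Im A<0$, $\Im A'<0$ and $A-A'$ has rank $r$, then $|\phi(A)-\phi(A')|\le\pi r$. Indeed, along the segment from $A$ to $A'$ the function $\phi$ is a continuous argument of the determinant. The determinant is a polynomial of degree at most $r$ in the parameter, with no zeros on the segment, and each linear factor turns by less than $\pi$. By \eqref{eq:Hn} we obtain
\begin{equation}\label{eq:rank}
|\phi(H-z)-\phi(\cH_n)|\le\pi m(n+\cR_n).
\end{equation}

Next consider an accepted step. Let $K_0=\diag(g_{i_-})$, $K_1=\iota^*R\iota$ and $K_u=(1-u)K_0+uK_1$. The increment $\phi(\cH_{n-1})-\phi(\cH_n)$ is the change of the argument of
\[
D(t,u):=\det(1+t\Delta K_u)
\]
along $u=1$, $0\le t\le1$. We claim that $D$ has no zeros in $[0,1]^2$.

By \eqref{eq:id} and \eqref{eq:ball}, both $K_0$ and $K_1$ satisfy $\Im K\ge K^*(\Im\Delta)K$. This condition is convex, so it holds for every $K_u$. Suppose that $\psi+t\Delta K_u\psi=0$, and let $\psi'=K_u\psi$. Then
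\[
t\langle\psi',(\Im\Delta)\psi'\rangle=\Im\langle\psi,K_u\psi\rangle\ge\langle\psi',(\Im\Delta)\psi'\rangle .
\]
For $t<1$ this forces $\psi'=0$, and hence $\psi=0$. For $t=1$, \eqref{eq:Dinv} and \eqref{eq:key} give
\[
D(1,u)=\det(1-u\sigma\Gamma)\prod_e\kappa_e^{-1},\qquad\kappa_e:=\kappa_i=\kappa_{\bar i}.
\]
The first factor is within $1/2$ of $1$, by the determinant bound in Lemma~\ref{lem:glue} applied to $u\Gamma$. This proves the claim.

Going around the square, we conclude that the increment equals $c_*(z)+\chi_n$, where $c_*(z)$ is the change of $\arg D(t,0)$ for $0\le t\le1$. This number is deterministic, and $|c_*|\le\pi m$. It is continuous on the upper half plane and tends to $0$ as $z\to\ii\infty$. Hence $c_*=-\sum_e\Im\log\kappa_e$, with the branch that vanishes at $\ii\infty$.

Finally, $\phi(\cH_N)+Nc_*=N\Im\Phi$, where $\Phi:=\sum_v\log g_v^{-1}-\sum_e\log\kappa_e$. By \eqref{eq:rec} and \eqref{eq:id},
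\[
\Phi'=-\sum_vg_v-\sum_ig_{i_-}|p_i|^2\zeta_i'+\sum_i\frac{|p_i|^2\zeta_i'\zeta_{\bar i}}{\kappa_i}=-\sum_vg_v .
\]
Comparing the behavior at $\ii\infty$ gives $\Phi=\int\log(t-z)\mu(\dd t)$, which is the formula of \cite{BBGSS}. There are $N-n-\cR_n$ accepted steps before time $n$, so the lemma follows from \eqref{eq:rank}. \qed

\subsection{Proof of Lemma \ref{lem:init}}\label{app:init}
At time $N$, the entry of $G$ between ports of types $\bar i$ and $j$ equals $-b_ib_jg_{i_+}$ if they are distinct and sit at the same vertex, which requires $i\to j$. Otherwise it vanishes. Since $b_i^2g_{i_+}=|p_i|\zeta_i$, conjugation by $\diag(f(b_i,b_i))$ turns $B_N^f$ into $\mathsf B^f$.

(i) By \eqref{eq:s}, the matrix $P_{ij}:=\mathsf B^{|x|^2}_{ij}s_j/s_i$ is substochastic on the closure of $\mathbb D$, and it is stochastic at $\eta=0$. The matrix $\mathsf B^{|x|^4}$ is conjugate to $(P_{ij}^2)_{ij}$. The latter is irreducible and substochastic, and its $i$-th row sum is less than one when $i_+$ has degree at least three. Its spectral radius is therefore less than one. The claim follows by compactness.

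(ii) For $f=x,x^2,xy$, the function $\det(1-\mathsf B^f(z))$ is algebraic and tends to $1$ at $\ii\infty$. So it has finitely many zeros.

(iii) At $\eta=0$, the Perron--Frobenius theorem shows that $1$ is a simple eigenvalue of $B_N^{|x|^2}$. By \eqref{eq:ward}, its right and left eigenvectors are $w$ and $\bar w$. Hence $\Pi$ is its spectral projection, which proves the first claim.

The entries of $\mathsf B^{x\bar y}$ are $(p_i/|p_i|)^2\mathsf B^{|x|^2}_{ij}$. Suppose that $1$ is an eigenvalue of this matrix. By the equality case in the Perron--Frobenius theorem, there are phases $\theta_i$ with $\theta_i=(p_i/|p_i|)^2\theta_j$ whenever $i\to j$. The product of the $p_i$ is then real along every non-backtracking cycle. Since backtracking contributes the factor $|p_i|^2$, it is real along every closed walk, and so $\beta=1$. \qed

\subsection{Proof of Lemma \ref{lem:ric}}\label{app:ric}
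Put $\widetilde B_n=B_n-\cE_n$, so that $\widetilde B_{n-1}=\widetilde B_n+(B_n^2-B_n)/n$. Let $B_*=B_{n_0}$ and $t_n=n/n_0$, and define
\[
\Psi_n:=\widetilde B_n\big(1-(1-t_n)B_*\big)-t_nB_* .
\]
Then $\Psi_{n_0}=0$, and a direct computation gives
\[
\Psi_{n-1}-\Psi_n=\frac1n(B_n-1)\Psi_n+O(h_n/n).
\]
Hence $\|\Psi_n\|\le Ct_n^{-C}h_n$.

Fix a small $\delta=\delta(C_0)$ and let $n'=\lceil\delta n_0\rceil$. For $n\ge n'$ the claim is trivial, so we may assume that $n'>n_1$. Then $t_{n'}\le2\delta$, and the inverse of $1-(1-t_{n'})B_*$ has norm at most $2C_0$. Choosing first $\delta$ and then $c$ small, we get
\[
\|\widetilde B_{n'}\|\le2C_0\big(2\delta C_0+C\delta^{-C}c\big)\le1/4 .
\]
As long as $\|B_n\|\le1/2$, we have
\[
\|\widetilde B_{n-1}\|\le\Big(1-\frac1{2n}\Big)\|\widetilde B_n\|+\frac{2h_n}n .
\]
By induction, for $n\le n'$,
\[
\|\widetilde B_n\|\le\frac14\prod_{l=n+1}^{n'}\Big(1-\frac1{2l}\Big)+4h_n\qquad\text{and}\qquad\|B_n\|\le\frac14+5c\le\frac12 .
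\]
The product is at most $(2n/n')^{1/2}$, which proves the lemma. \qed

\subsection{Modifications for uniform regular graphs: Proof of Theorem \ref{thm:reg}}\label{app:reg}
We start with the configuration model, which is a uniform perfect matching of the $Nd$ half-edges. Split the half-edges uniformly at random into two types $i$ and $\bar i$, each of size $N':=Nd/2$, and condition on this splitting. A uniform bijection between the two types then produces the configuration model. We run the flow from time $N'$, with $p=1$, $q=0$ and
\[
\zeta_i=\zeta_{\bar i}=\zeta,\qquad\zeta^{-1}=-z-(d-1)\zeta,\qquad g^{-1}=-z-d\zeta .
\]
The identities \eqref{eq:id} and \eqref{eq:Hn} hold, and the diagonal of $G_{N'}$ vanishes. In Appendix~\ref{app:phase}, $\Phi$ becomes $\log g^{-1}-\frac d2\log\kappa$, and the same differentiation gives $\Phi'=-g$. Apart from this, the structure of a lift was used only through Lemma~\ref{lem:init}, which we now replace.

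Two distinct ports at the same vertex have $G_{ac}=-\zeta$ at time $N'$. Therefore $B^f_{N'}=f(-\zeta,-\zeta)\,\nu$, where $\nu$ is a nonnegative $2\times2$ matrix with row sums $d-1$. Since $(d-1)|\zeta|^2\le1$, the row sums of $B_{N'}^{|x|^4}$ are at most $1/2$, for every splitting. This proves Theorem~\ref{thm:main} for the configuration model.

For Theorem~\ref{thm:clt}, note that $\nu\to(d-1)\Pi$ in probability, where all entries of $\Pi$ equal $1/2$. At real bulk energies we have
\[
(d-1)|\zeta|^2=1,\qquad|(d-1)\zeta|=\sqrt{d-1}\ne1,\qquad(d-1)\zeta^2\ne1,
\]
the last because $\zeta$ is not real. So all matrices $1-\widehat B^f_{N'}$ have bounded inverses with probability $1-o(1)$, and the proof in Section~\ref{sec:clt} applies with $\mathcal S=\emptyset$.

Finally, the uniform simple graph is the configuration model conditioned on simplicity, an event whose probability is bounded below \cite{Bo}. This transfers Theorem~\ref{thm:main}, Corollary~\ref{cor:rig} and all estimates which hold with probability $1-o(1)$. It remains to transfer the martingale limit theorem. Let $n_3=\lfloor N'/\log N\rfloor$. The part of the martingale in \eqref{eq:mart} with $n>n_3$ has variance $O(\log\log N)$ and can be dropped. The remaining part obeys the same central limit theorem after conditioning on any $\cF_{n_3}$-measurable event of probability at least $c$. We take the event that the edges revealed before time $n_3$ form a simple graph. The expected number of edges which are loops or belong to multiple edges is $O(1)$, and the order of the edges is uniform. So this event differs from simplicity by a set of probability $O(n_3/N)=o(1)$. \qed

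\end{document}
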